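\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\pf}{\noindent{\it Proof.}\hspace{2ex}}
\newcommand{\epfv}{\hspace*{\fill}\rule{1ex}{1.4ex}\vspace{1em}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\tr}{\mathrm{Tr}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{\bf Modular invariance for the diagonal conformal field theory of a
unitary vertex operator algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a simple unitary vertex operator algebra, with no rationality or
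cofiniteness assumption. We construct the diagonal full conformal field theory
of $V$. Its state space is a Hilbert space, possibly with continuous spectrum,
on which the left and right chiral algebras are commutants of each other. Every
Riemann surface whose components all have incoming and outgoing boundary acts
by a bounded operator, and these operators satisfy Segal's sewing axiom. We
prove that the $q$-$\overline{q}$-traces with two or more insertions converge,
are doubly periodic and are modular invariant. For the Virasoro vertex operator
algebra of any central charge $c>1$, the theory has the spectrum of Liouville
theory.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

In this paper we attach a full conformal field theory to every simple unitary
vertex operator algebra, and we prove that it is modular invariant.

Huang and Kong \cite{HK1} constructed a conformal full field algebra on
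$\bigoplus_{a}W^{a}\otimes (W^{a})'$, where $W^{a}$ runs through the
irreducible modules of a simple vertex operator algebra $V$. In \cite{HK2} they
proved that its genus-one correlation functions converge, are doubly periodic
and are modular invariant. This was a step towards theories in the sense of
Segal \cite{S}. They assume that $V$ is $C_{2}$-cofinite, that its modules are
completely reducible and that the vacuum is unique. Their proof computes the
matrix of $\tau\mapsto -1/\tau$ on finite-dimensional spaces of one-point
functions. It does not apply to the Heisenberg algebra, or to the Virasoro
algebra with $c\ge 1$, where the sum over $a$ should become an integral.

We replace all three assumptions by unitarity. More precisely, let $V$ be any
simple unitary vertex operator algebra, of central charge $c$. We construct a
nonzero Hilbert space $\F$ with the following properties.
\begin{enumerate}
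\item[(i)] Let $\Sigma$ be a compact Riemann surface of any genus with
parametrized boundary, such that every component has an incoming and an
outgoing circle. Then $\Sigma$ defines a nonzero bounded operator between tensor
powers of $\F$. Up to nonzero scalars, sewing of surfaces corresponds to
composition of operators (Theorems \ref{bounded} and \ref{sewing}).
\item[(ii)] For plane domains the scalars can be removed (Theorem
\ref{algebra}). This gives a full field algebra without a vacuum vector.
\item[(iii)] The space $\F$ is diagonal: the left and right chiral algebras
generate commutants of each other (Theorem \ref{diagonal}).
\item[(iv)] For $n\ge 2$, the $n$-point traces with the factor
$q^{L^{L}(0)-c/24}\,\overline{q}^{\,L^{R}(0)-c/24}$ converge, are doubly periodic
and are modular invariant, with no scalar ambiguity (Theorem \ref{main}).
\end{enumerate}
When $V$ is strongly rational, $\F$ is the completion of the space used by Huang
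and Kong. When $V$ is the Virasoro algebra with $c>1$, it is the direct integral
of Verma modules that occurs in Liouville theory.

The result has limits. It does not cover the nonunitary algebras treated in
\cite{HK2}. Surfaces without boundary have to be excluded, since the partition
function diverges when the spectrum is continuous. We obtain one-point
functions on the torus only for states that are products of two states. In the
examples we identify the state spaces, but we do not compare the structure
constants with those of \cite{HK1} or with the DOZZ formula.

The categorical constructions of full theories in \cite{FFFS}, \cite{KR},
\cite{FS} and \cite{W} start from a finite category, semisimple or not. Segal's
axioms for Liouville theory with $c>25$ were proved by probabilistic methods in
\cite{GKRV}. The closest work in our generality is that of Gui \cite{G}, who
constructs from a conformal net a Minkowskian version of the diagonal theory,
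possibly without vacuum. We are concerned with the Euclidean theory on Riemann
surfaces. Our analytic input is the chiral genus-zero theory of Henriques and
Tener \cite{HT2}, together with the strong locality of unitary vertex operator
algebras \cite{SL}. Henriques and Tener announce in \cite{HT2} later work that
will construct full theories from conformal nets.

Several ideas in the proof have earlier sources. Recovering the closed sector
from an open sector goes back to \cite{L} and \cite{C}. The use of the
handlebody $\Sigma\times[0,1]$ is from \cite{FFFS}. Our spaces $H_{\Sigma}$ are
analogues of the spaces defined by Connes fusion in \cite{BDH}. The role of
$\Delta^{1/4}$ in Section 1 is modelled on \cite{BDL}. For the partition function
on a torus, the positivity in Section 3 is the spatial positivity studied in
\cite{BCM}. The main new points are the estimate in Proposition \ref{mono} and
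the sewing argument in Section 4. Neither decomposes anything into modules.

The paper is organized as follows. Section 1 recalls the chiral genus-zero
theory. In Section 2 we define chiral correlation functions on the boundary of a
handlebody. In Section 3 we prove reflection positivity and the norm estimates.
Section 4 constructs the operators in all genera. In Section 5 we normalize the
genus-zero operators and describe the state space. Modular invariance is proved
in Section 6.

\section{Chiral genus-zero correlation functions}

We fix a simple unitary vertex operator algebra $V$ in the sense of \cite{CKLW}.
Let $\theta$ be its PCT operator, $H$ its Hilbert space completion, $\Omega$ its
vacuum and $T$ its stress tensor. Let $\D$ be the closed unit disc. A
{\it parametrized disc} in a Riemann surface is a univalent map defined near
$\D$.

An {\it insertion} is a vector of $V$ placed at a point with a local coordinate.
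We write $\Conf(U)$ for the span of the finite sets of insertions at distinct
interior points of $U$. Its elements are called {\it configurations}, and
$\emptyset$ is the empty one. The {\it mirror image} $\overline{\alpha}$ of
$\alpha$ lies on the conjugate surface. It is obtained by applying $\theta$ to the
vectors and conjugating the coordinates and the coefficients.

We use the following known results.

\begin{thm}\label{input}
\begin{enumerate}
\item[(a)] {\rm (\cite[Theorem 1.1]{SL}, \cite{HT1}.)} The fields of $V$ generate
a conformal net $\A$ on $H$, whose associated vertex operator algebra is $V$.
\item[(b)] {\rm (\cite[Theorems A and B and the appendix]{HT2}, \cite{HT1}.)} The
operator $r^{L(0)}$ is trace class for $0<r<1$. Every closed disc $D$ has a
Hilbert space $H(D)$, with $H(\D)=H$, on which $\A(J)$ acts for intervals
$J\subset\partial D$. Elements $x_{j}\in\A(J_{j})$ on disjoint intervals in $D$
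(``worms'') define vectors $|x_{1}\cdots x_{k}\ra$ that span a dense subspace of
$H(D)$. A worm on $\partial D$ acts as the corresponding operator. Every
holomorphic embedding $f:D_{1}\sqcup\cdots\sqcup D_{n}\to D$, whose image may meet
$\partial D$, defines a bounded operator
$$Y_{f}:H(D_{1})\otimes\cdots\otimes H(D_{n})\to H(D)$$
that sends worms and point insertions to their images. These operators respect
composition and depend holomorphically on $f$ in norm.
\end{enumerate}
\end{thm}

So for $n$ disjoint parametrized discs in a Riemann sphere, the usual
correlation function on $V^{\otimes n}$ extends to a bounded functional on
$H^{\otimes n}$. It takes the value $1$ on $\Omega^{\otimes n}$, and passing to mirror
images conjugates it. We write $\doteq$ for equality up to a nonzero scalar that
does not depend on the insertions. If a sphere $S$ is sewn from spheres $S_{1}$
and $S_{2}$ along two parametrized discs, by $zw=1$, then
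\begin{equation}\label{sew0}
\sum_{v}\la\alpha_{1}\,v\ra_{S_{1}}\,\la\theta v\;\alpha_{2}\ra_{S_{2}}
\doteq\la\alpha_{1}\alpha_{2}\ra_{S},
\end{equation}
where $v$ runs through an orthonormal basis of $H$ (see \cite{H1} and
\cite{HT2}).

Let $I$ be the upper semicircle and $M=\A(I)$. Let $R_{s}$ be the rotation of the
Riemann sphere by the angle $s$ about the points $\pm1$ that moves $I$ into $\D$.
Then $R=R_{\pi/2}$ takes $I$ to the real diameter. By the Bisognano--Wichmann
theorem (see \cite{CKLW}), the modular conjugation of $(M,\Omega)$ is $\theta$, and
for $0\le s\le\pi/2$ the power $\Delta^{s/2\pi}$ of the modular operator acts as
$R_{s}$ on point insertions in the upper half-disc.

We use the same letters $\Omega$, $\theta$, $\Delta$ for tensor powers. Let
$P\subset H^{\otimes m}$ be the natural cone of $M^{\otimes m}$. It is self-dual and
is fixed pointwise by $\theta$ \cite{T}. By Kaplansky's density theorem it is the
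closure of the set of vectors $\Delta^{1/4}x^{*}x\Omega$, where $x$ runs through the
algebraic tensor power of $\bigcup_{J\Subset I}\A(J)$.

\begin{lemma}\label{cone}
Let $D_{1},\dots,D_{k}$ be discs. In the union of their doubles, let
$f_{1},\dots,f_{m}$ be disjoint parametrized discs that commute with the
reflections and map the lower half-disc into $\bigsqcup D_{j}$. Let $\alpha$ be a
configuration in $\bigsqcup D_{j}$ outside these discs, and let
$a\in\bigotimes H(D_{j})$ be its vector. For $x$ as above, let $\tilde{x}$ be its
image under the maps $f_{i}\circ R$. Then
\begin{equation}\label{cone-eq}
\la\overline{\alpha}\,\alpha\;\Delta^{1/4}x\Omega\ra=\la a,\tilde{x}a\ra,
\end{equation}
where $\Delta^{1/4}x\Omega$ is inserted in $f_{1},\dots,f_{m}$. In particular, the
functional $v\mapsto\la\overline{\alpha}\,\alpha\,v\ra$ is the inner product with a
vector $p(\alpha)\in P$.
\end{lemma}
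\pf
Let $y\in\A(J)$ with $J\Subset I$. Choose a disc $B$ in the closed upper
half-disc with $J\subset\partial B$, and let $\iota:B\to\D$ be the inclusion. We have
$Y_{R\circ\iota}=\Delta^{1/4}Y_{\iota}$ on point insertions, and hence on $H(B)$,
because $\Delta^{1/4}$ is closed. Applying this to $|y\ra$ shows that
$\Delta^{1/4}y\Omega$ is the worm $R_{*}y$ on the diameter.

The left side of (\ref{cone-eq}) is therefore the correlation function of
$\overline{\alpha}$, $\alpha$ and the worms $\tilde{x}$, which lie on the circles
$\partial D_{j}$. By Theorem \ref{input}(b) we may first combine $\alpha$ and the
worms into the vector $\tilde{x}a$. Pairing a vector of $\bigotimes H(D_{j})$ with
$\overline{\alpha}$ is taking its inner product with $a$. This proves
(\ref{cone-eq}).

Since $x\mapsto\tilde{x}$ is a $*$-homomorphism, the functional is nonnegative
on $P$. The last assertion follows from self-duality.
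\epfv

\section{Chiral correlation functions on handlebodies}

A {\it filled surface} is a closed Riemann surface $X$, possibly disconnected,
given as the boundary of a union of handlebodies. A {\it meridian} is an
analytically parametrized simple closed curve in $X$ that bounds a disc in the
filling. A {\it cut system} is a finite set of meridians that bound disjoint
discs cutting the filling into balls.

Given a cut system, we cut $X$ along it and glue a copy of $\D$, called a
{\it cap}, to each side of each curve. The result is a union of spheres. For a
configuration $\alpha$ that avoids the curves, we contract the correlation
functions of these spheres as in (\ref{sew0}). Every cap can be enlarged
slightly, so each contracted index carries a trace class factor $r^{L(0)}$. The
sum therefore converges absolutely.

\begin{prop}\label{amp}
Up to nonzero scalars, these sums are restrictions of one nonzero functional
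$\la\,\cdot\,\ra_{X}$ on $\Conf(X)$. It is holomorphic in the points and coordinates
of the insertions. For $n$ disjoint parametrized discs that avoid a given
configuration, it extends to a bounded functional on $H^{\otimes n}$.

Suppose that $k$ disjoint meridians separate $X$ into $X_{1}$ and $X_{2}$, and let
$X_{1}^{\circ}$ be $X_{1}$ with $k$ caps. Then for $\alpha_{i}\in\Conf(X_{i})$,
\begin{equation}\label{factor}
\la\alpha_{1}\alpha_{2}\ra_{X}\doteq\la\alpha_{1}\,\Xi(\alpha_{2})\ra_{X_{1}^{\circ}},
\end{equation}
where the vector $\Xi(\alpha_{2})\in H^{\otimes k}$ is inserted in the caps and
depends only on $\alpha_{2}$ and on $X_{2}$ with its filling.
\end{prop}
\pf
By (\ref{sew0}), adding a curve to a cut system changes the sum by a nonzero
scalar that does not depend on $\alpha$. Any two cut systems are connected by
adding and removing curves. To see this, make them transverse, using parallel
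copies, and remove the closed intersections of their discs. An outermost arc on
a disc of the second system splits a disc of the first system into two new
discs. We add these two and remove the old one. This gives a cut system with
fewer intersections. When no intersections remain, the union of the two systems
is a cut system.

All these moves can be made away from any given finite set of points or
disjoint discs. So the sums can be normalized to agree wherever two of them are
defined. Holomorphy and boundedness follow from Theorem \ref{input}. Formula
(\ref{factor}) follows by using a cut system that contains the $k$ meridians.

It remains to show that the functional is nonzero. Suppose that $X'$ is obtained
from $X$ by changing the complex structure inside a disc $B$. We apply
(\ref{factor}) to $\partial B$ and obtain a vector $v_{B}\in H$, depending only on the
change, with
\begin{equation}\label{surgery}
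\la\alpha\ra_{X'}\doteq\la\alpha\,v_{B}\ra_{X}\qquad\mbox{for $\alpha$ outside $B$.}
\end{equation}
If $\la\,\cdot\,\ra_{X}$ vanishes, then so does $\la\,\cdot\,\ra_{X'}$, by holomorphy. Any two
complex structures are connected by finitely many such changes: multiply the
Beltrami coefficient by the partial sums of a partition of unity. So it suffices
to treat one complex structure. If we insert long cylinders along a cut system,
the sum for $\alpha=\emptyset$ tends to $1$.
\epfv

Families of surfaces will always be piecewise real analytic in their
parameters. We allow contour integrals of $T$ as insertions, since they are
limits of Riemann sums.

\begin{lemma}\label{ward}
Let $X_{t}$ be obtained from $X$ by regluing along disjoint analytic curves
$C_{j}$, with velocity fields $\chi_{j}$. Fix a holomorphic coordinate near each
curve, and put
$$\beta_{t}=\frac{1}{2\pi i}\sum_{j}\oint_{C_{j}}\chi_{j}(z)T(z)\,dz .$$
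Then $\la\,\cdot\,\ra_{X_{t}}$ can be normalized to be smooth in $t$, and
$$\partial_{t}\la\alpha\ra_{X_{t}}
=\la\beta_{t}\alpha\ra_{X_{t}}+\lambda(t)\la\alpha\ra_{X_{t}}$$
for $\alpha$ away from the $C_{j}$, with $\lambda$ independent of $\alpha$. The same
holds when vectors of $H$ are inserted in fixed discs.
\end{lemma}
\pf
We complexify $t$. Locally in $t$, the family is holomorphically trivial near each
curve of a cut system. The spheres with their caps then vary holomorphically,
and so does the sum, by Theorem \ref{input}(b). By the genus-zero Ward identity,
its derivative is given by integrals of $T$ around the caps and the insertions.
The vector fields in these integrals represent the same deformation of $X$ and
its insertions as the $\chi_{j}$. By Cauchy's theorem, the two sets of integrals
differ only by Schwarzian terms, which do not depend on $\alpha$.
\epfv

We call a normalization {\it parallel} if $\lambda=0$. Along a path it exists and is
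unique up to a constant. We shall use the following consequence. If the
regluing takes place in $X_{1}$ and both sides of (\ref{factor}) have parallel
normalizations, then the scalar in (\ref{factor}) does not depend on $t$.
Indeed, both sides are nonzero solutions of the same differential equation.

\section{Reflection positivity and norm estimates}

A {\it bordered surface} $\Sigma$ is a compact Riemann surface each of whose
components has nonempty boundary. Its double $\Sigma\cup\overline{\Sigma}$ is filled
by $\Sigma\times[0,1]$. The double of an arc with ends on $\partial\Sigma$ is a
meridian. We always take such arcs to be analytic and orthogonal to the
boundary.

\begin{prop}\label{pos}
The functional on the double can be normalized by $\la\emptyset\ra=1$. Then
$\la\overline{\alpha}\,\alpha\ra\ge0$ for all $\alpha\in\Conf(\Sigma)$.
\end{prop}
\pf
Choose disjoint arcs that avoid $\alpha$ and cut $\Sigma$ into discs. Thicken
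each arc to a narrow rectangle. We call the rectangles white and the remaining
discs black. The doubles of the long sides of the rectangles form a cut system.
We parametrize them compatibly with the reflection, so that the caps of the
black pieces are as in Lemma \ref{cone}.

The black pieces give a vector $p(\alpha)\in P$. In the caps of the white pieces
the two half-discs are interchanged. But $(-1)^{L(0)}$ interchanges $M$ and $M'$
and preserves $P$. So the white pieces also give a vector $p_{0}\in P$. Since
$\theta$ fixes $P$, the contraction is
\begin{equation}\label{pairing}
\la\overline{\alpha}\,\alpha\ra\doteq\la p_{0},p(\alpha)\ra\ge0 .
\end{equation}
Suppose that this vanishes for $\alpha=\emptyset$. By the Cauchy--Schwarz
inequality, $\la\alpha\ra=0$ for all $\alpha$ in the black pieces. By holomorphy the
functional then vanishes identically, which contradicts Proposition \ref{amp}.
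\epfv

Let $H_{\Sigma}$ be the Hilbert space obtained from $\Conf(\Sigma)$ with the norm
$\|\alpha\|_{\Sigma}^{2}=\la\overline{\alpha}\,\alpha\ra$. For a disc it is $H(D)$, and
disjoint unions give tensor products. By Proposition \ref{amp}, vectors of $H$
inserted in disjoint discs of $\Sigma$ define vectors of $H_{\Sigma}$.

The vector of a configuration depends holomorphically on its points. So if an
open set $U$ meets every component of $\Sigma$, then $\Conf(U)$ is dense in
$H_{\Sigma}$. Moreover, an identity between holomorphic functions of a
configuration holds on $\Conf(\Sigma)$ as soon as it holds on $\Conf(U)$.

\begin{prop}\label{mono}
Let $\Sigma_{0}\subset\Sigma_{1}$ be bordered surfaces, such that each boundary
circle of $\Sigma_{0}$ lies either in $\partial\Sigma_{1}$ or in the interior of
$\Sigma_{1}$. Assume that every component of $\Sigma_{1}\setminus\Sigma_{0}$ is
adjacent to $\Sigma_{0}$ and contains a boundary circle of $\Sigma_{1}$. Then
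$\|\alpha\|_{\Sigma_{1}}\le C\|\alpha\|_{\Sigma_{0}}$ for all
$\alpha\in\Conf(\Sigma_{0})$, with $C$ independent of $\alpha$.
\end{prop}
\pf
Call an inclusion $\Sigma'\subset\Sigma''$ {\it elementary} if there is a system of
arcs in $\Sigma'$ that cuts both surfaces into discs, and whose ends lie where the
two surfaces locally coincide.

By the assumption, $\Sigma_{1}$ is obtained from $\Sigma_{0}$ by attaching finitely
many bands, with smoothed corners, and then collars. Attaching a band is
elementary: use a system of arcs that includes one small arc around each foot of
the band. Attaching collars is a composite of two elementary inclusions, each of
which leaves an arc of every boundary circle in place. So it suffices to treat
an elementary inclusion.

We use the same white rectangles in both surfaces. The black pieces of
$\Sigma'$, with their half-caps, embed in those of $\Sigma''$. Let $Y$ be the tensor
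product of the corresponding operators of Theorem \ref{input}(b). If $\alpha$ lies in
the black pieces of $\Sigma'$ and has the vector $a$ there, then its vector in the
black pieces of $\Sigma''$ is $Ya$.

The diameters of the caps lie on both boundaries. Hence $Y$ intertwines the
operators $\tilde{x}$ of Lemma \ref{cone}, and
$$\la p''(\alpha),\Delta^{1/4}x^{*}x\Omega\ra=\|Y\tilde{x}a\|^{2}
\le\|Y\|^{2}\,\|\tilde{x}a\|^{2}
=\|Y\|^{2}\la p'(\alpha),\Delta^{1/4}x^{*}x\Omega\ra .$$
So $\|Y\|^{2}p'(\alpha)-p''(\alpha)\in P$. Pairing with $p_{0}$ and using
(\ref{pairing}), we obtain the estimate for $\alpha$ in the black pieces. It
defines a bounded operator $H_{\Sigma'}\to H_{\Sigma''}$. By holomorphy, this
operator agrees with the inclusion on all configurations.
\epfv

The next lemma says that $H_{\Sigma}$ does not see the complex structure away from
the boundary.

\begin{lemma}\label{change}
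Let $\Sigma$ and $\Sigma'$ be two complex structures on one bordered surface that
coincide near the boundary. There is an isometry $u:H_{\Sigma'}\to H_{\Sigma}$
with the following property. Let $X$ be any filled surface that contains $\Sigma$,
and let $X'$ be obtained by replacing $\Sigma$ with $\Sigma'$. Let $\beta$ be a
configuration outside $\Sigma$ such that $\alpha\mapsto\la\alpha\beta\ra_{X}$ is bounded
on $H_{\Sigma}$. Then
\begin{equation}\label{change-eq}
\la\alpha\beta\ra_{X'}\doteq\la(u\alpha)\,\beta\ra_{X}
\qquad\mbox{for all }\alpha\in\Conf(\Sigma').
\end{equation}
If $X$ is reglued outside $\Sigma$ and both normalizations are parallel, then the
scalar in (\ref{change-eq}) is constant.
\end{lemma}
\pf
First suppose that the two structures differ only inside a disc $B$. For
$\alpha$ outside $B$, put $u_{0}\alpha=\alpha\,v_{B}\in H_{\Sigma}$, with $v_{B}$ as in
(\ref{surgery}). Applying (\ref{surgery}) to both halves of the double gives
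$\|\alpha\|_{\Sigma'}^{2}\doteq\|u_{0}\alpha\|_{\Sigma}^{2}$. So a positive multiple
$u$ of $u_{0}$ extends to an isometry.

For $\alpha$ outside $B$, formula (\ref{change-eq}) is (\ref{surgery}). It extends to
all $\alpha$ by holomorphy. The statement about the scalar follows from the remark
after Lemma \ref{ward}.

Formula (\ref{change-eq}) shows that $\alpha\mapsto\la\alpha\beta\ra_{X'}$ is bounded on
$H_{\Sigma'}$. So we can iterate, and the general case follows from a partition of
unity as in Proposition \ref{amp}.
\epfv

Taking for $X$ the double of $\Sigma$, we obtain
\begin{equation}\label{cs}
|\la\alpha\,\overline{\beta}\ra_{\Sigma'\cup\overline{\Sigma}}|
\le C\,\|\alpha\|_{\Sigma'}\|\beta\|_{\Sigma}
\qquad\mbox{for }\alpha\in\Conf(\Sigma'),\ \beta\in\Conf(\Sigma).
\end{equation}

\section{The diagonal theory in all genera}

Let $A_{\ell}=\{e^{-\ell}\le|z|\le1\}$ and $A=A_{1}$. The state space of the full
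theory is
$$\F=H_{A}.$$
The two boundary circles of $A$ carry the left and the right chiral parts. The
map $z\mapsto\overline{z}$ induces an antiunitary involution $\Theta$ of $\F$.

A {\it cobordism} is a compact Riemann surface $\Sigma$ with analytically
parametrized boundary circles, each labelled as incoming or outgoing. It looks
like $|z|\ge1$ near an incoming circle and like $|z|\le1$ near an outgoing one. We
call it {\it admissible} if every component has circles of both kinds.

Attach the half-annulus $e^{-1/2}\le|z|\le1$ to each incoming circle of $\Sigma$,
and its mirror image to each outgoing circle. Let $X(\Sigma)$ be the double of the
resulting bordered surface. It consists of $\Sigma$, of $\overline{\Sigma}$, of a copy
of $A$ for each of the $n$ incoming circles, and of a copy of $\overline{A}$ for each
of the $m$ outgoing circles. For $\xi\in\Conf(A)^{\otimes n}$,
$\eta\in\Conf(A)^{\otimes m}$ and a configuration $\beta$ in
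$\Sigma\cup\overline{\Sigma}$, we set
\begin{equation}\label{defZ}
\la\eta,Z(\Sigma;\beta)\xi\ra=\la\xi\,\beta\,\overline{\eta}\ra_{X(\Sigma)},
\qquad Z(\Sigma)=Z(\Sigma;\emptyset),
\end{equation}
with the normalization $\la\emptyset\ra=1$. The form $Z(\Sigma)$ is nonzero, and it
depends only on the isomorphism class of the cobordism.

Two properties are immediate. Conjugating $\Sigma$ and interchanging the two kinds
of circles replaces $Z(\Sigma)$ by its adjoint. Relabelling one circle, and
reversing its parametrization, transposes that tensor factor by means of
$\Theta$. We call the second operation {\it turning} the circle.

\begin{thm}\label{bounded}
If $\Sigma$ is admissible, then $Z(\Sigma;\beta)$ is a bounded operator
$\F^{\otimes n}\to\F^{\otimes m}$.
\end{thm}
\pf
Let $\Sigma_{1}$ be $\Sigma$ with a full copy of $A$ attached to each incoming
circle. Let $\Sigma_{2}$ be $\Sigma$ with a full copy of $A$ attached to each outgoing
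circle. Then $X(\Sigma)=\Sigma_{1}\cup\overline{\Sigma}_{2}$. Sliding the equator of
$X(\Sigma)$ along the annuli identifies this filled surface with the double of
$\Sigma_{2}$, except for the complex structure in the interior of one half.

We may assume that $\beta=\beta_{1}\overline{\beta}_{2}$ with
$\beta_{i}\in\Conf(\Sigma)$. By (\ref{cs}),
$$|\la\xi\,\beta\,\overline{\eta}\ra|
\le C\,\|\xi\beta_{1}\|_{\Sigma_{1}}\,\|\eta\beta_{2}\|_{\Sigma_{2}}.$$
We apply Proposition \ref{mono} to the subsurface of $\Sigma_{1}$ that consists of the
$n$ annuli and of small discs around the points of $\beta_{1}$. Its hypothesis holds
because $\Sigma$ is admissible. This gives
$\|\xi\beta_{1}\|_{\Sigma_{1}}\le C'\|\xi\|$. In the same way
$\|\eta\beta_{2}\|_{\Sigma_{2}}\le C''\|\eta\|$.
\epfv

We call a family $N(t)Z(\Sigma_{t})$ parallel if the corresponding functional on
$X(\Sigma_{t})$ is parallel. Here $\Sigma_{t}$ is reglued along interior curves and
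$\overline{\Sigma}_{t}$ along their mirror images.

\begin{thm}\label{sewing}
Let $\Sigma'$ and $\Sigma''$ be admissible. Let $\Sigma$ be obtained by sewing the $k$
outgoing circles of $\Sigma'$ to $k$ of the incoming circles of $\Sigma''$. Then
\begin{equation}\label{sew-eq}
Z(\Sigma'';\beta'')\,\bigl(Z(\Sigma';\beta')\otimes1\bigr)
=\kappa\,Z(\Sigma;\beta'\beta''),
\end{equation}
where $\kappa\ne0$ does not depend on $\beta'$ and $\beta''$. If one of $\Sigma'$ and
$\Sigma''$ varies in a family, and the operators are replaced by parallel multiples,
then $\kappa$ is constant.
\end{thm}
\pf
Let $Q$ be $\Sigma'$ with the half-annuli attached to its incoming circles. We call
the far ends of these half-annuli the {\it free boundary} of $Q$. Every component
of $Q$ has some free boundary. So we can choose $k$ disjoint arcs with ends on the
free boundary, such that the $j$-th arc cuts off an annulus $B_{j}$ that contains the
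$j$-th outgoing circle. We choose them so that the $B_{j}$ avoid $\beta'$. Both sides
of (\ref{sew-eq}) are bounded, so it suffices to apply them to configurations $\xi$
that lie outside the doubles of the $B_{j}$.

The doubles of the arcs are meridians of $X(\Sigma)$, and they separate it. By
(\ref{factor}), we can replace the side that contains $\xi$ and $\beta'$ by $k$ caps,
carrying a vector $\Xi(\xi\beta')\in H^{\otimes k}$. Let $\hat{B}_{j}$ be the double of
$B_{j}$ along its free boundary, together with its cap. It is an annulus. The new
filled surface is $X(\Sigma'')$ with $k$ copies of $A$ replaced by
$\hat{B}_{1},\dots,\hat{B}_{k}$.

Identify $\hat{B}_{j}$ with $A$ by a diffeomorphism that commutes with the
reflections and is given near the boundary by the parametrizations. This
identification respects the fillings. Let
$u:\bigotimes H_{\hat{B}_{j}}\to\F^{\otimes k}$ be the isometry of Lemma
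\ref{change}. The boundedness required in that lemma is Theorem \ref{bounded} for
$\Sigma''$. Writing $\xi''$ for the states on the other incoming circles of
$\Sigma''$, we obtain
\begin{equation}\label{sew-1}
Z(\Sigma;\beta'\beta'')(\xi\otimes\xi'')
\doteq Z(\Sigma'';\beta'')\bigl(u\,\Xi(\xi\beta')\otimes\xi''\bigr).
\end{equation}

The vector $u\,\Xi(\xi\beta')$ does not depend on $\Sigma''$. We can therefore repeat
the argument with $X(\Sigma'')$ replaced by $k$ copies of $A\cup\overline{A}$, where
the boundedness holds by the definition of $\F$. This gives
$Z(\Sigma';\beta')\xi\doteq u\,\Xi(\xi\beta')$, and (\ref{sew-eq}) follows. The scalar
$\kappa$ is determined by the empty configurations, so it does not depend on the
choices made.

If $\Sigma''$ varies, the scalar in (\ref{sew-1}) is constant for parallel
normalizations, by Lemma \ref{change} and the remark after Lemma \ref{ward}. If
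$\Sigma'$ varies, we turn circles to interchange the roles of the two surfaces.
\epfv

\section{The full field algebra and its state space}

For $n\ge1$, let $U_{n}$ be the space of $n$-tuples $f=(f_{1},\dots,f_{n})$ of
disjoint parametrized discs in the interior of $\D$. Let $\Sigma_{f}$ be $\D$ with
their interiors removed, and with the unit circle outgoing. For $f\in U_{n}$ and
$g\in U_{m}$, we obtain $f\circ_{i}g\in U_{n+m-1}$ by replacing $f_{i}$ with the discs
$f_{i}\circ g_{j}$. Let $U(\varphi)$ be the unitary operator on $\F$ induced by
rotating $A$ through the angle $\varphi$.

\begin{thm}\label{algebra}
There are nonzero multiples $\Y_{f}$ of the operators $Z(\Sigma_{f})$ that are
equivariant under permutations and satisfy
\begin{equation}\label{operad}
\Y_{f}\circ_{i}\Y_{g}=\Y_{f\circ_{i}g}.
\end{equation}
They are parallel for the coordinate of $\D$. There is a self-adjoint operator
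$\dd$, bounded below, such that
$\Y_{z\mapsto re^{i\varphi}z}=r^{\dd}\,U(\varphi)$.
\end{thm}
\pf
For a vector field $\chi$ holomorphic near $\D$, let $\mathbb{L}(\chi)$ be the operation
on configurations in $A$ that inserts $\frac{1}{2\pi i}\oint\chi T\,dz$ near the outer
circle, plus its mirror image near the inner circle. Consider the space generated
from $\Conf(A)$ by these operations. A family $\Y_{t}=N(t)Z(\Sigma_{f_{t}})$ is
parallel if and only if, weakly on this space,
\begin{equation}\label{conn}
\partial_{t}\Y_{t}=\Y_{t}\sum_{i}\mathbb{L}_{i}(\dot{f}_{i}/f_{i}').
\end{equation}
No Schwarzian term appears, since it would be the contour integral of a function
that is holomorphic in a disc. The operators $L(k)$ with $k\ge-1$ satisfy the Witt
relations, and the fields $\dot{f}_{i}/f_{i}'$ satisfy the Maurer--Cartan equation.
Hence (\ref{conn}) is a flat connection on the lines $\C Z(\Sigma_{f})$. By Theorem
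\ref{sewing} and deformation of contours, a composite of parallel families is
parallel.

The holonomy is trivial. Indeed, $H_{1}(U_{n})$ is generated by the rotation of a
single disc and the rigid rotation of a pair of discs inside a larger disc. By the
Ward identity, parallel transport along these paths inserts the operator
$U(\varphi)$ at the appropriate circle, and $U(2\pi)=1$. So each $U_{n}$ has a parallel
section, unique up to a constant. For $f=(f_{1},-f_{1})$ we have
$U(\pi)Z(\Sigma_{f})=Z(\Sigma_{-f})$. So the section is invariant under
transpositions. Since $U_{n}\times U_{m}$ is connected, (\ref{operad}) holds up to
constants $a_{n,m}\ne0$.

We normalize the section on $U_{1}$ so that $\Y_{z\mapsto rz}\to1$ weakly on
configurations as $r\to1$. The scalar equation for $N$ is real, by the reflection
symmetry. So the operators $\Y_{z\mapsto rz}$ are self-adjoint and $a_{1,1}>0$. The
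operators $a_{1,1}^{-1}\Y_{z\mapsto rz}$ form a semigroup of bounded positive
operators, which tends to a projection as $r\to1$. It follows that $a_{1,1}=1$ and
that $\Y_{z\mapsto rz}=r^{\dd}$.

Associativity of composition gives $a_{n,1}=a_{1,n}=1$. We fix any section on
$U_{2}$, and we normalize the sections for $n\ge3$ by $a_{n-1,2}=1$. Associativity then
gives $a_{n,m}=a_{n,m-1}$, so all the constants are $1$.
\epfv

We define $L^{L}(0)$ and $L^{R}(0)$ by $\dd=L^{L}(0)+L^{R}(0)$ and
$U(\varphi)=e^{i\varphi(L^{L}(0)-L^{R}(0))}$. Then
$\Y_{z\mapsto\lambda z}=\lambda^{L^{L}(0)}\overline{\lambda}{}^{L^{R}(0)}$. Let
$F\subset\F$ be the dense subspace of vectors with bounded spectrum for $\dd$. For
$\xi_{i}\in F$ and distinct $z_{i}\in\C$, put
$$m_{n}(\xi_{1},\dots,\xi_{n};z_{1},\overline{z}_{1},\dots,z_{n},\overline{z}_{n})
=\rho^{\dd}\,\Y_{f}(r^{-\dd}\xi_{1}\otimes\cdots\otimes r^{-\dd}\xi_{n}),$$
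where $f_{i}(z)=(z_{i}+rz)/\rho$, with $r$ small and $\rho$ large. This lies in the
antidual of $F$, and by (\ref{operad}) it does not depend on $r$ or $\rho$. These are
the correlation function maps of the theory. They have the permutation property of
\cite{HK1}, and (\ref{operad}) takes the place of the convergence property.

We now describe $\F$. The space $\mathcal{C}=\bigoplus_{\ell>0}\Conf(A_{\ell})$ is a
$*$-algebra. The product stacks annuli, and the involution is the reflection
$z\mapsto e^{-\ell}/\overline{z}$. Left and right multiplication attach annuli with
insertions to the two circles of $A$. They are the actions of the left and right
chiral algebras.

\begin{thm}\label{diagonal}
Left and right multiplication by $\mathcal{C}$ define bounded operators on $\F$. They
generate von Neumann algebras $\mathcal{N}$ and $\mathcal{N}'$ that are commutants
of each other. Moreover, $\F=L^{2}(\mathcal{N})$ for a semifinite trace on
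$\mathcal{N}$.
\end{thm}
\pf
Fill the torus $\C^{\times}/e^{\ell\Z}$ so that the radial circles are meridians. For
$\alpha\in\Conf(A_{\ell})$, let $t(\alpha)$ be its correlation function on this
torus. We choose the normalization that is parallel in $\ell$ and has
$t(\emptyset)=1$ at $\ell=2$. Then $t$ is a Hermitian trace on $\mathcal{C}$, and
$t(\eta^{*}\xi)=\la\eta,\xi\ra$ for $\xi,\eta\in\Conf(A)$.

Apply Lemma \ref{change} and (\ref{cs}) to $A_{\ell}$ and $A$. For each
$\alpha\in\Conf(A_{\ell})$ we obtain a vector $\iota\alpha\in\F$ such that
$t(\beta\alpha)=t(\beta\,\iota\alpha)$ for all $\beta\in\mathcal{C}$. The scalar in
Lemma \ref{change} does not depend on the length of $\beta$, because $t$ is parallel.
Using this identity twice gives $t(\beta^{*}\alpha)=\la\iota\beta,\iota\alpha\ra$. So
$\F$ is the Hilbert space completion of $\mathcal{C}$ with respect to $t$.

By Proposition \ref{mono}, left multiplication by $\alpha$ is bounded on the dense
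subspace $\Conf(A)$. The same holds for $\alpha^{*}$, so by taking adjoints it is
bounded on all of $\mathcal{C}$. Products are dense, and the involution is isometric
because $t$ is a trace. Thus $\mathcal{C}$ modulo its null space is a Hilbert algebra
with an isometric involution. The assertions are the commutation theorem for such
algebras \cite{T}.
\epfv

\begin{rema}
{\rm Cutting the torus along one meridian shows that $t$ is the transform, under
$\tau\mapsto-1/\tau$, of the trace function of $V$. This identifies $\F$ in examples.

If $V$ is strongly rational, then $t$ is a multiple of
$\sum_{a}S_{ea}\tr_{W^{a}}$ by \cite{Z}. All $S_{ea}$ are nonzero \cite{H2}, and the
$W^{a}$ are unitary \cite{O}. So $F=\bigoplus_{a}W^{a}\otimes(W^{a})'$.

Let $V$ be the Virasoro vertex operator algebra with $c=1+6(b+b^{-1})^{2}>1$. Let
$M_{p}$ be the Verma module of lowest weight $(c-1)/24+p^{2}$. Trace functions are
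determined by characters through the Ward identities. So the Gaussian integral for
the transform of the vacuum character shows that $t$ is a multiple of
$$\int_{0}^{\infty}\sinh(2\pi bp)\sinh(2\pi p/b)\,\tr_{M_{p}}\,dp .$$
The $M_{p}$ are irreducible and are separated by their lowest weights. Hence
$\F\cong\int_{0}^{\infty}M_{p}\otimes\overline{M}_{p}\,dp$, with Hilbert space
completions understood. Here $r^{\dd}$ is not even compact, so the theory has no
partition function.}
\end{rema}

\section{Modular invariance}

Let $\omega=(\omega_{1},\omega_{2})$ be a basis of a lattice $\Lambda\subset\C$, with
$\tau=\omega_{2}/\omega_{1}$ in the upper half plane, and put $q=e^{2\pi i\tau}$. Let
$f=(f_{1},\dots,f_{n})$ be disjoint parametrized discs in $\C/\Lambda$ that avoid a
circle $w_{0}+\R\omega_{1}$. The map $e(w)=e^{2\pi i(w-w_{0})/\omega_{1}}$ carries them
into the annulus $|q|<|z|<1$. For $\xi\in\F^{\otimes n}$ we consider
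\begin{equation}\label{defG}
G(f;\omega)(\xi)=|q|^{-c/12}\,
\tr_{\F}\,\Y_{(qz,\;e\circ f_{1},\dots,\,e\circ f_{n})}(\,\cdot\,\otimes\xi).
\end{equation}
The disc $qz$ and the prefactor together supply
$q^{L^{L}(0)-c/24}\,\overline{q}^{\,L^{R}(0)-c/24}$. The map $e$ supplies the change of
coordinate denoted by $\mathcal{U}$ in \cite{HK2}.

\begin{prop}\label{trace}
Let $n\ge2$ and $\xi=\xi_{1}\otimes\cdots\otimes\xi_{n}$. Then the operator in
(\ref{defG}) is trace class, and $G(f;\omega)$ is a bounded multilinear form that does
not depend on $w_{0}$. It is a nonzero multiple of the form (\ref{defZ}) for the
torus $\C/\Lambda$ with the $n$ discs removed.
\end{prop}
\pf
Choose a parametrized disc that contains $q\D$ and $e\circ f_{1}$ and avoids the
other discs. By (\ref{operad}), the operator is a product $x_{2}x_{1}$, where each
factor contains at least one of the $\xi_{i}$.

In the surface of $x_{j}$, turn the circle on which $x_{j}$ acts. The surface remains
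admissible, because a circle carrying some $\xi_{i}$ is still incoming. By Theorem
\ref{bounded}, the kernel of $x_{j}$ is a vector of $\F\otimes\F$ that depends boundedly
on the $\xi_{i}$. So $x_{1}$ and $x_{2}$ are Hilbert--Schmidt, and $x_{2}x_{1}$ is trace
class. Its trace is the contraction of the two kernels. By Theorem \ref{sewing},
applied along two circles, this is a nonzero multiple of the form of the torus.

Two choices of $w_{0}$ at different heights cut the torus into two annuli. By
(\ref{operad}), the corresponding operators are the products of the operators of
these annuli in the two orders. So they have the same trace. Two choices at the same
height can be compared with a third.
\epfv

For $\xi_{i}\in F$ and $z_{1},\dots,z_{n}$ distinct modulo $\Z+\Z\tau$, we define the
{\it genus-one correlation function}
$$m^{(1)}_{n}(\xi_{1},\dots,\xi_{n};z_{1},\dots,z_{n};\tau)
=G(f;1,\tau)(r^{-\dd}\xi_{1}\otimes\cdots\otimes r^{-\dd}\xi_{n}),$$
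where $f_{i}(z)=z_{i}+rz$ and $r$ is small. By (\ref{operad}) it does not depend on $r$.
It is not holomorphic in general; we omit the conjugate variables from the notation.

\begin{thm}\label{main}
Let $V$ be a simple unitary vertex operator algebra, and let $n\ge2$. The functions
$m^{(1)}_{n}$ of its diagonal theory are given by absolutely convergent traces. They
are smooth, symmetric, not all zero, and doubly periodic in each $z_{i}$ with periods
$1$ and $\tau$. For $\left(\begin{smallmatrix}a&b\\ c'&d\end{smallmatrix}\right)\in
SL(2,\Z)$, put $\sigma=(c'\tau+d)^{-1}$ and
$\xi_{i}'=\sigma^{L^{L}(0)}\,\overline{\sigma}^{\,L^{R}(0)}\xi_{i}$. Then
$$m^{(1)}_{n}\Bigl(\xi_{1}',\dots,\xi_{n}';\sigma z_{1},\dots,\sigma z_{n};
\frac{a\tau+b}{c'\tau+d}\Bigr)
=m^{(1)}_{n}(\xi_{1},\dots,\xi_{n};z_{1},\dots,z_{n};\tau).$$
\end{thm}
\pf
Convergence, symmetry, nonvanishing and periodicity follow from Theorem
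\ref{algebra} and Proposition \ref{trace}.

For smoothness, note that a small change of $z_{i}$ or $\tau$ amounts to composing a
fixed form with an operator $\Y_{g}$, where $g\in U_{1}$ is affine. On the semigroup of
such $g$, the function $\|\Y_{g}\|$ is lower semicontinuous and submultiplicative. By
Baire's theorem it is locally bounded. Write $g=h\circ g'$ with $h$ fixed, and move
the contour in (\ref{conn}) into $\Sigma_{h}$. This expresses the derivatives of
$\Y_{g}$ as bounded operators composed with $\Y_{g'}$. So $\Y_{g}$ is smooth in norm.

We turn to modular invariance. By definition, $G$ is unchanged when $f$ and $\omega$
are multiplied by the same complex number. So we have to show that, for small round
discs, $G(f;\omega)$ does not depend on the basis $\omega$ of $\Lambda$.

Suppose that the discs lie inside the parallelogram with vertex $w_{0}$ and sides
$\omega_{1}$ and $\omega_{2}$. By Proposition \ref{trace}, $G$ is a multiple of the form of
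the torus. We write $G(\beta)$ for the same multiple of this form with an additional
insertion $\beta$. We claim that for every variation of $f$ and $\omega$ we have, on
configurations,
\begin{equation}\label{pde}
\dot{G}=G(\beta)+G(\overline{\beta}),
\end{equation}
where, with $T$ taken in the flat coordinate $w$,
$$\beta=\frac{1}{2\pi i}\Bigl(\sum_{i}\oint(\dot{f}_{i}\circ f_{i}^{-1})\,T\,dw
+\dot{\omega}_{2}\int_{w_{0}}^{w_{0}+\omega_{1}}T\,dw
-\dot{\omega}_{1}\int_{w_{0}}^{w_{0}+\omega_{2}}T\,dw\Bigr).$$

First let $\dot{\omega}_{1}=0$. We vary the two factors $x_{1}$ and $x_{2}$ of Proposition
\ref{trace} one at a time. By Theorems \ref{sewing} and \ref{algebra}, the trace is
parallel for the coordinate $z=e(w)$. The two stress tensors are related by
$$T(w)=(2\pi i/\omega_{1})^{2}\bigl(z^{2}T(z)-c/24\bigr).$$
The constant term contributes nothing to the integrals around the discs $f_{i}$. In
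the integral along $\omega_{1}$ it matches the derivative of $|q|^{-c/12}$. This gives
(\ref{pde}).

Next let $\dot{\omega}_{j}=\lambda\omega_{j}$ and $\dot{f}_{i}=\lambda f_{i}$ with
$\lambda\in\C$. Then $\dot{G}=0$. The right side of (\ref{pde}) also vanishes, by Cauchy's
theorem for $wT(w)$ on the parallelogram and the periodicity of $T(w)$. These two kinds
of variations span all variations, so the claim is proved.

The substitution $S:(\omega_{1},\omega_{2})\mapsto(\omega_{2},-\omega_{1})$ preserves the
parallelogram and the insertion $\beta$. Hence $G(f;\omega)$ and $G(f;S\omega)$ both
satisfy (\ref{pde}). By Proposition \ref{trace} they are nonzero multiples of the same
form. So their ratio is locally constant. The space of parallelograms containing $n$
small round discs is connected, and any $n$ distinct points of a torus lie inside some
such parallelogram. Thus $G(f;S\omega)=\epsilon\,G(f;\omega)$ for a constant $\epsilon$.

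The substitution $(\omega_{1},\omega_{2})\mapsto(\omega_{1},\omega_{2}+\omega_{1})$ changes
nothing in (\ref{defG}). Together with $S$ it generates $SL(2,\Z)$. So $SL(2,\Z)$ acts
on $G$ by a character that is trivial on this substitution. Its conjugates generate
$SL(2,\Z)$, and therefore the character is trivial.
\epfv

\end{document}
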